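# Chowla–Selberg gamma quotients have irrationality exponent 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohen and Zudilin bounded the irrationality exponents of twenty algebraic multiples of Chowla–Selberg gamma quotients. We prove that the exponent is exactly 2, for every discriminant and every nonzero real algebraic multiple. The upper bound 2 also holds for approximation in any fixed number field, and for quotients of beta values.

## 1. Introduction

Let $D<0$ be a fundamental discriminant. Let $h_D$ and $w_D$ be the class number and the number of roots of unity of $\mathbb Q(\sqrt D)$, and put
$$\mathrm{CS}(D)=\Bigg(\prod_{j=1}^{|D|}\Gamma\Big(\frac j{|D|}\Big)^{(\frac Dj)}\Bigg)^{w_D/(2h_D)} .$$

All number fields are taken inside $\mathbb C$, and $h$ is the absolute logarithmic Weil height. For a number field $k$, put $\tau=1/[k:\mathbb Q]$ if $k\subset\mathbb R$ and $\tau=2/[k:\mathbb Q]$ otherwise. For $\xi\in\mathbb C$, let $\mu_k(\xi)$ be the infimum of the $\kappa>0$ for which
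$$0<|\xi-\beta|^{\tau}<e^{-\kappa h(\beta)}$$
has only finitely many solutions $\beta\in k$. For irrational real $\xi$, the number $\mu(\xi)=\mu_{\mathbb Q}(\xi)$ is the usual irrationality exponent, and $\mu(\xi)\ge2$ by Dirichlet's theorem.

### Previous results

Cohen and Zudilin [CZ] bounded $\mu(\alpha\,\mathrm{CS}(D))$ for twenty pairs $(\alpha,D)$ with $\alpha$ algebraic and $h_D\le2$. For example,
$$\mu(\mathrm{CS}(-3))<5.548,\qquad \mu(5^{-1/4}\mathrm{CS}(-4))<3.453,\qquad \mu(\mathrm{CS}(-7))<5.282 .$$
Their bounds range from $2.478$ (for $D=-163$) to $2598.6$ (for $D=-51$). Their list does not include $\mathrm{CS}(-4)$, $\mathrm{CS}(-8)$ or $\mathrm{CS}(-11)$. I know of no later improvement of these bounds.

In September 2026 OpenAI [O] proved that $\mu(\pi)=2$. The method was extended to logarithms by Liu, Jiang and Zhang [LJZ] and by G. V. Chudnovsky [C2]. G. V. and D. V. Chudnovsky [CC] then proved that the nonzero real periods of CM elliptic curves over $\mathbb Q$ have exponent 2. Those periods are particular algebraic multiples of $\sqrt{\pi\,\mathrm{CS}(D)}$ with $h_D=1$. Their theorem does not cover quasi-periods, general algebraic multiples, or the numbers $\mathrm{CS}(D)$.

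### New results

**Theorem 1.** *For every fundamental discriminant $D<0$ and every nonzero real algebraic number $\alpha$,*
$$\mu(\alpha\,\mathrm{CS}(D))=2 .$$
*Moreover, $\mu_k(\alpha\,\mathrm{CS}(D))\le2$ for every $\alpha\in\overline{\mathbb Q}^{\times}$ and every number field $k$.*

In particular, all twenty bounds of [CZ] are replaced by the exact value. Since $\mu(x)\le j\mu(x^j)$, we also get $\mu(\Gamma(1/4)/\Gamma(3/4))\le4$ and $\mu(\Gamma(1/3)/\Gamma(2/3))\le6$. The bound for the latter in [CZ] is $16.644$. Like Roth's theorem, and unlike [CZ], our results are ineffective: they do not bound the heights of the exceptional approximations.

**Theorem 2.**

1. *Let $a,b,a',b'\in\mathbb Q$, with none of $a,b,a+b,a',b',a'+b'$ an integer, and let $\mathrm B$ be Euler's beta function. Then $\mu_k\big(\alpha\,\mathrm B(a,b)/\mathrm B(a',b')\big)\le2$ for every $\alpha\in\overline{\mathbb Q}^\times$ and every $k$.*
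2. *Let $\omega$ be a nonzero real period of a Weierstrass function with rational invariants, with or without CM, and let $\eta$ be the corresponding quasi-period. Then $\mu(\eta/\omega)=2$. In particular, the complete elliptic integrals of modulus $s$ satisfy $\mu(\mathbf E(s)/\mathbf K(s))=2$ whenever $s^2\in\mathbb Q\cap(0,1)$.*

Both theorems follow from a general criterion.

**Theorem 3.** *Let $k\subset F$ be number fields, $A/F$ an abelian variety of dimension $n$, and $\lambda,\lambda'\in H^1_{\rm dR}(A/F)$. Let $\xi\in\mathbb C$ and let $r\ge1$ be an integer. Assume:*

*(a) For all but finitely many $\beta\in k$, the class $\lambda-\beta\lambda'$ has a nonzero period on every nonzero abelian subvariety of $A_{\mathbb C}$.*

*(b) For every embedding $\sigma:F\to\mathbb C$ that is the identity on $k$, the group*
$$\Lambda_\sigma^0=\Big\{\gamma\in H_1(A^\sigma(\mathbb C),\mathbb Z):\ \int_\gamma\lambda^\sigma=\xi\int_\gamma\lambda'^\sigma\Big\}$$
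*has rank at least $r$.*

*Then $\mu_k(\xi)\le 2n/r$.*

### Method and credit

The underlying strategy is that of [O]. From it I take the use of many approximations of widely separated heights, weighted simplices of exponents, a curve inequality on a blow-up, and truncation to control denominators. The role of conjugate embeddings that see the same approximation appears in [C2]. Expanding abelian integrals in algebraic local parameters is a device of Chudnovsky [C1].

The zero estimate uses the product-theorem argument of Philippon [P] and Faltings [Fa], in the spirit of the proofs of Dyson's lemma in [EV] and [N]. The Schwarz lemma follows the method of Bombieri and Lang [BL].

The new ingredients are a one-point zero estimate on abelian varieties of any dimension, the criterion of Theorem 3, and the construction in Proposition 4. That construction enlarges the abelian variety until (b) holds with $r=n$ at every embedding, which removes all dependence on $h_D$ and on the degree of $\alpha$. No result from the 2026 preprints is used in the proofs.

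## 2. Theorem 3 implies Theorems 1 and 2

Call $\varpi\in\mathbb C^\times$ a *pure period* if there are an abelian variety $A_0$ over a number field $F_0$, a class $\lambda_0\in H^1_{\rm dR}(A_0/F_0)$, and a Galois number field $M$ with the following property. For every embedding $\sigma$ of $F_0$, integration of $\lambda_0^\sigma$ is a bijection
$$H_1(A_0^\sigma(\mathbb C),\mathbb Q)\longrightarrow c_\sigma\varpi M$$
for some $c_\sigma\in\overline{\mathbb Q}^\times$. A nonzero algebraic multiple of a pure period is pure.

**Proposition 4.** *If $\varpi_1,\varpi_2$ are pure periods, then $\mu_k(\varpi_1/\varpi_2)\le2$ for every $k$.*

*Proof.* Put $\xi=\varpi_1/\varpi_2$. If $\xi$ is algebraic, the assertion is Roth's theorem over $k$ [BG, Theorem 6.2.3]. Assume that $\xi$ is transcendental.

Let $(A_j,\lambda_j,M_j)$ be the data attached to $\varpi_j$. Choose a Galois number field $F$ containing $k$, $M_1$, $M_2$, both fields of definition, and the finitely many constants $c_\sigma$. For $j=1,2$, choose a basis $(b_{jl})_l$ of $F$ over $M_j$. Put
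$$A=A_1^{[F:M_1]}\times A_2^{[F:M_2]},\qquad \lambda=\sum_l b_{1l}\,\mathrm{pr}_{1l}^*\lambda_1,\qquad \lambda'=\sum_l b_{2l}\,\mathrm{pr}_{2l}^*\lambda_2,$$
where $\mathrm{pr}_{jl}$ is the projection to the $l$-th copy of $A_j$. Since $2\dim A_j=[M_j:\mathbb Q]$, we have $n=\dim A=[F:\mathbb Q]$.

Every embedding $\sigma$ of $F$ preserves $F$ and $M_j$, so $(\sigma b_{jl})_l$ is again a basis of $F$ over $M_j$. Hence
$$\gamma\longmapsto\Big(\varpi_1^{-1}\int_\gamma\lambda^\sigma,\ \varpi_2^{-1}\int_\gamma\lambda'^\sigma\Big)$$
is a $\mathbb Q$-linear bijection $H_1(A^\sigma(\mathbb C),\mathbb Q)\to F^2$. It maps $\Lambda^0_\sigma\otimes\mathbb Q$ onto the diagonal, so (b) holds with $r=n$.

For $\beta\in k^\times$ and $x,y\in F$, the equation $x\varpi_1=\beta y\varpi_2$ forces $x=y=0$. Thus $\lambda-\beta\lambda'$ has a nonzero period on every nonzero homology class, and (a) holds. Theorem 3 now applies. ∎

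*Proof of Theorem 1.* Let $K=\mathbb Q(\sqrt D)$. Take an elliptic curve $E$ with CM by $\mathcal O_K$, defined together with its endomorphisms over a number field $F_0\supset K$. Then $H^1_{\rm dR}(E/F_0)$ has a basis $\lambda_1,\lambda_2$ of eigenvectors for $K$, with $\lambda_1$ holomorphic.

Write $H_1(E(\mathbb C),\mathbb Q)=K\gamma_0$ and $\varpi_j=\int_{\gamma_0}\lambda_j$. Integration of $\lambda_j$ maps $K\gamma_0$ bijectively onto $K\varpi_j$.

Each conjugate $E^\sigma$ also has CM by $\mathcal O_K$, so there is an isogeny $E\to E^\sigma$ over $\overline{\mathbb Q}$. Pull-back by it preserves eigenlines and holomorphic classes, so it sends $\lambda_j^\sigma$ into $\overline{\mathbb Q}^\times\lambda_j$. Therefore $\varpi_1$ and $\varpi_2$ are pure, with $M=K$.

Legendre's relation for the cycles $\gamma_0$ and $\sqrt D\,\gamma_0$ gives $\varpi_1\varpi_2\in\overline{\mathbb Q}^\times\pi$. The Chowla–Selberg formula [SC, G] gives $\varpi_1^2\in\overline{\mathbb Q}^\times\pi\,\mathrm{CS}(D)$. Hence $\varpi_1/\varpi_2\in\overline{\mathbb Q}^\times\mathrm{CS}(D)$, and every $\alpha\,\mathrm{CS}(D)$ is a quotient of pure periods. Proposition 4 gives the upper bound.

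By Schneider's theorem [S], a nonzero period of an elliptic curve over $\overline{\mathbb Q}$ and its quasi-period are linearly independent over $\overline{\mathbb Q}$. So $\mathrm{CS}(D)$ is transcendental, and Dirichlet's theorem gives the lower bound for real $\alpha$. ∎

*Proof of Theorem 2.* (1) It suffices to show that $\mathrm B(a,b)$ is pure. After changing it by a nonzero rational factor, we may assume $a=i/q$ and $b=j/q$, with $0<i,j<q$, $\gcd(i,j,q)=1$ and $i+j\ne q$.

The group $G$ of pairs of $q$-th roots of unity acts on the Fermat curve $x^q+y^q=1$. Put $\chi(\zeta_1,\zeta_2)=\zeta_1^i\zeta_2^j$, $\zeta=\exp(2\pi\sqrt{-1}/q)$ and $M=\mathbb Q(\zeta)$. We use the following facts from [G] and Rohrlich's appendix to it. The form $\lambda_0=x^{i-1}y^{j-q}dx$ is of the second kind. The first rational homology of the complete curve is a cyclic module $\mathbb Q[G]\gamma_0$, and
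$$\int_{g\gamma_0}\lambda_0=\chi(g)\,(1-\zeta^i)(1-\zeta^j)\,\mathrm B(a,b)/q\qquad(g\in G).$$

Let $\mathbf e\in\mathbb Q[G]$ be the idempotent for which $\chi:\mathbf e\,\mathbb Q[G]\to M$ is an isomorphism. It is invariant under $g\mapsto g^c$ for $c$ prime to $q$. So the image $A_0$ of an integral multiple of $\mathbf e$ in the Jacobian is defined over $\mathbb Q$, as is the class induced on it by $\lambda_0$. Integration maps $H_1(A_0(\mathbb C),\mathbb Q)=\mathbf e\,\mathbb Q[G]\gamma_0$ bijectively onto $\mathrm B(a,b)M$. Thus $\mathrm B(a,b)$ is pure, with $F_0=\mathbb Q$.

(2) Apply Theorem 3 to the elliptic curve, with $F=k=\mathbb Q$, $\lambda=-x\,dx/y$, $\lambda'=dx/y$, $\xi=\eta/\omega$ and $n=r=1$. Condition (a) holds because the two classes are independent. The number $\xi$ is irrational by Schneider's theorem. For the curve with roots $e_1=(2-s^2)/3$, $e_3=e_1-1$, $e_2=e_3+s^2$, the classical formulas give $\eta/\omega=\mathbf E(s)/\mathbf K(s)-e_1$. ∎

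The rest of the paper proves Theorem 3.

## 3. Quasi-periodic functions and a Schwarz lemma

In §§3–4, $A=\mathbb C^n/\Lambda$ is a complex abelian variety and $\Theta$ is an effective very ample divisor whose support does not contain $0$. Let $\vartheta$ be a theta function with divisor $\Theta$. We regard $H^0(A,L\Theta)$ as the space of rational functions with poles bounded by $L\Theta$.

Let $\mathcal Q(\Theta)$ be the space of meromorphic functions $f$ on $\mathbb C^n$ such that $\vartheta f$ is entire and
$$f[\gamma]:=f(z+\gamma)-f(z)$$
is constant for each $\gamma\in\Lambda$. Call $f$ *nondegenerate* if, for every nonzero abelian subvariety $A'$, the homomorphism $\gamma\mapsto f[\gamma]$ is nonzero on $H_1(A',\mathbb Z)\subset\Lambda$.

The functional equation of $\vartheta$ and the bound $f[\gamma]=O(|\gamma|)$ give
$$|\vartheta(z)|,\ |(\vartheta f)(z)|\le \exp\big(O(1+|z|^2)\big). \tag{1}$$

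For a polynomial $G$, let $\|G\|$ be the sum of the absolute values of its coefficients.

**Lemma 5.** *Let $g_1,\dots,g_j\in\mathcal Q(\Theta)$. There are an integer $c\geq 1$ and a neighbourhood $\mathcal U$ of $0\in\mathbb C^n$ with the following property. Let $L\ge1$ be an integer, let $R\ge c$, and let $G$ be a polynomial of total degree at most $2L$. If $\psi=G(g_1,\dots,g_j)$ vanishes to order at least $cL$ at every $\gamma\in\Lambda$ with $|\gamma|\le R$, then*
$$|\psi|\le\|G\|\,e^{-LR^2}\quad\text{on }\mathcal U .$$

*Proof.* The function $\Psi=\vartheta^{2L}\psi$ is entire, and we may assume it is not identically zero. Choose $\mathcal U$ inside the unit ball so that $|\vartheta|^{-2}\le e^{c_1}$ on $\mathcal U$. Here and below, the $c_i$ are positive constants independent of $c,L,R,G$.

Fix $z_0\in\mathcal U$, and let $S(\rho)$ be the mean of $\log|\Psi|$ on the sphere $|z-z_0|=\rho$. Let $V(a,\rho)$ be the $(2n-2)$-dimensional volume, with multiplicities, of the zero divisor of $\Psi$ in the ball $|z-a|<\rho$, divided by the volume of the unit ball of $\mathbb C^{n-1}$. Jensen's formula and Lelong's inequality [De, Chapter III] state that
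$$S(\rho_2)-S(\rho_1)=\int_{\rho_1}^{\rho_2}V(z_0,\rho)\,\frac{d\rho}{\rho^{2n-1}},\qquad V(a,\rho)\ge\rho^{2n-2}\operatorname{ord}_a\Psi .$$

Take disjoint balls of a fixed radius around the points of $\Lambda$. If $R$ is large and $R/4\le\rho\le R/2$, the ball $|z-z_0|<\rho$ contains at least $c_2\rho^{2n}$ of them, and their centres satisfy $|\gamma|\le R$. Hence
$$S(R/2)-S(R/4)\ge c_3\,cLR^2 .$$
By (1), $S(R/2)\le\log\|G\|+c_4LR^2$. By subharmonicity, $\log|\Psi(z_0)|\le S(R/4)$. It suffices to take $c$ large, with $c_3c\ge c_1+c_4+1$. ∎

## 4. A zero estimate

Let $m\ge1$ and $N=n+m$. Let $0<\theta_0<\theta<1$ with $\theta_0$ rational, and put
$$\delta=\frac{\theta-\theta_0}{N},\qquad \Delta=3^nN!\,(\Theta^n)\,(N/\delta)^N .$$
Let $H,L,T,w_1,\dots,w_m$ be positive integers such that the $d_i=H/w_i$ are integers and
$$(\Theta^n)L\le\delta T, \tag{2}$$
$$d_1\le L,\qquad T>\Delta d_1,\qquad d_i>\Delta d_{i+1}\quad(1\le i<m). \tag{3}$$
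In particular $L\le T$. If $a\in\mathbb N^m$ satisfies $w\cdot a\le H$, then $a_i\le d_i$ and $|a|\le L$.

Give the monomial $z^su^b$, and the corresponding partial derivative, the *weight*
$$\frac{|s|}T+\frac{w\cdot b}H\qquad(s\in\mathbb N^n,\ b\in\mathbb N^m).$$
The *index* of a nonzero power series is the least weight of a monomial occurring in it.

**Proposition 6.** *Let $f_1,\dots,f_m\in\mathcal Q(\Theta)$ be nondegenerate, with $f_i(0)=0$. Let*
$$P=\sum_{w\cdot a\le H}P_a(z)X^a\ne0,\qquad P_a\in H^0(A,L\Theta).$$
*If $\Phi(z,u)=P\big(z,f_1(z)+u_1,\dots,f_m(z)+u_m\big)$ has index at least $\theta$ at the origin, then*
$$\theta_0^N\,T^n\le\binom Nn(\Theta^n)(3L)^n. \tag{4}$$

No independence between the $f_i$ is assumed, and conditions (2) and (3) do not involve them.

On $U=(A\setminus\Theta)\times\mathbb A^m$, the $z_l$ and the $u_i=X_i-f_i(z)$ are local analytic coordinates, well defined up to additive constants. The forms
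$$(\omega_1,\dots,\omega_N)=(dz_1,\dots,dz_n,du_1,\dots,du_m)$$
are regular algebraic forms on $U$. The dual derivations commute, and are
$$\partial_l=\frac{\partial}{\partial z_l}+\sum_i\frac{\partial f_i}{\partial z_l}\frac{\partial}{\partial X_i}\quad(l\le n),\qquad \partial_{n+i}=\frac{\partial}{\partial X_i}.$$
Put $(T_1,\dots,T_N)=(T,\dots,T,d_1,\dots,d_m)$, so that $\partial^\alpha$ has weight $\sum_j\alpha_j/T_j$.

**Lemma 7.** *Let $C\subset U$ be an irreducible curve with nonconstant projection to $A$. Then some $\partial^\alpha P$ of weight at most $\theta-\theta_0$ does not vanish identically on $C$.*

*Proof.* Suppose otherwise. For $0\le p\le N$, let $V_p\subset U$ be the common zero set of the $\partial^\alpha P$ of weight at most $p\delta$. Choose irreducible components $Z_p$ of $V_p$ with
$$C\subset Z_N\subset\dots\subset Z_0\ne U .$$
Their dimensions lie between $1$ and $N-1$, so $Z_p=Z_{p+1}=:Z$ for some $p<N$.

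Let $(\mathcal O,\mathfrak m)$ be the local ring of $U$ at the generic point of $Z$. The derivatives of $P$ of weight at most $p\delta$ generate an $\mathfrak m$-primary ideal $\mathcal J$. Let $\ell$ be the length of $\mathcal O/\mathcal J$.

Call $J\subset\{1,\dots,N\}$ a *basis* if the $\omega_j|_Z$, $j\in J$, form a basis of $\Omega_{\mathbb C(Z)/\mathbb C}$. Let $I$ be the basis consisting of those $j$ for which $\omega_j|_Z$ is not in the span of its predecessors.

*Step 1: for every basis $J$,*
$$\ell\ge\prod_{j\notin J}\frac{\delta T_j}N. \tag{5}$$
By the conormal exact sequence, there are $y_j\in\mathfrak m$, for $j\notin J$, such that the matrix $(\partial_iy_j)_{i,j\notin J}$ is the identity modulo $\mathfrak m$. Consider the multi-indices $\alpha$ supported outside $J$ with $\alpha_j\le\delta T_j/N$. They have weight at most $\delta$. List them as $\alpha^1,\alpha^2,\dots$ in order of nondecreasing total degree, and put
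$$\mathfrak q_i=\{\varphi\in\mathcal O:\ \partial^{\alpha^1}\varphi,\dots,\partial^{\alpha^i}\varphi\in\mathfrak m\},\qquad \mathfrak q_0=\mathcal O .$$
These are ideals, by Leibniz's rule. They contain $\mathcal J$, because $Z\subset V_{p+1}$. Finally $y^{\alpha^i}\in\mathfrak q_{i-1}\setminus\mathfrak q_i$. So $\ell$ is at least the number of multi-indices in the list, which gives (5).

*Step 2: we have*
$$\ell\prod_{j\in I}T_j\le3^nN!\,(\Theta^n)\prod_{j=1}^NT_j. \tag{6}$$
On $A\times(\mathbb P^1)^m$ consider the very ample class $\mathcal L=3T\Theta+\sum_i d_i\mathsf h_i$, where $\mathsf h_i$ is the hyperplane class of the $i$-th line. Each $\partial_l$ with $l\le n$ adds at most $2\Theta$ to the poles of the coefficients. No $\partial_j$ increases a degree in $X_i$. Since $L\le T$, the generators of $\mathcal J$ are therefore sections of $\mathcal L$.

Take $\operatorname{codim}Z$ general linear combinations of them. They form a system of parameters of the regular local ring $\mathcal O$. Their intersection multiplicity along the closure $\overline Z$ equals their colength, which is at least $\ell$. Bézout's inequality [Fu, §12.3] gives
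$$\ell\,(\mathcal L^{\dim Z}\cdot\overline Z)\le(\mathcal L^N)=\frac{N!}{n!}(3T)^n(\Theta^n)\prod_i d_i .$$

Let $Z'\subset A$ be the projection of $\overline Z$, and $n'$ its dimension. Then $I$ contains exactly $n'$ indices $\le n$. Since $du_i\equiv dX_i$ modulo the $dz_l$, the $X_i$ with $n+i\in I$ form a transcendence basis of $\mathbb C(Z)$ over $\mathbb C(Z')$. By the projection formula,
$$\Big(\Theta^{n'}\cdot\prod_{n+i\in I}\mathsf h_i\cdot\overline Z\Big)\ge1 .$$
All other terms in the expansion of $(\mathcal L^{\dim Z}\cdot\overline Z)$ are nonnegative. So this degree is at least $\prod_{j\in I}T_j$, which proves (6).

*Step 3: $du_i|_Z\ne0$ for every $i$.* Suppose that $du_i|_Z=0$. Since $Z\supset C$, there is an irreducible curve in $Z$ that meets the smooth locus of $Z$ and has nonconstant projection to $A$. Let $C'$ be its smooth projective model.

On $C'$ we have $df_i=dX_i$. Hence $f_i[\gamma]=0$ for every $\gamma$ in the image of $H_1(C',\mathbb Z)\to\Lambda$. This image has finite index in $H_1(A',\mathbb Z)$, where $A'\ne0$ is the image of the Jacobian of $C'$. This contradicts nondegeneracy.

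*Step 4: conclusion.* By (5) and (6), every basis $J$ satisfies
$$\prod_{j\in I}T_j\le\Delta\prod_{j\in J}T_j .$$
Suppose some $j>n$ is not in $I$. By Step 3, $\omega_j|_Z$ is a nonzero combination of the $\omega_{j'}|_Z$ with $j'\in I$ and $j'<j$. Exchanging a suitable such $j'$ for $j$ gives a basis $J$. Then $T_{j'}\le\Delta T_j$, contrary to (3).

So $I$ contains $n+1,\dots,N$, and therefore $Z=(Z'\setminus\Theta)\times\mathbb A^m$. Let $z_0\in\mathbb C^n$ lie over a point of $Z'\setminus\Theta$. Since $Z\subset V_1$, we have $\partial_z^s\Phi(z_0,u)=0$ for all $u$ and all $|s|\le\delta T$.

Choose $a$ with $P_a\ne0$ and $|a|$ maximal. Then $P_a$ is the coefficient of $u^a$ in $\Phi$, so it vanishes at $z_0$ to order greater than $\delta T$. But the multiplicity at any point of a divisor in $|L\Theta|$ is at most its degree $L(\Theta^n)$. This contradicts (2). ∎

*Proof of Proposition 6.* Let $W=A\times\mathbb P^m$, with affine coordinates $Y_1,\dots,Y_m$ and hyperplane class $\mathsf h$ on $\mathbb P^m$. Substitute $X_i=Y_i^{w_i}$, so that $u_i=Y_i^{w_i}-f_i(z)$. At the point $o=(0,0)$ consider the ideal
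$$\mathfrak a=(z_1^T,\dots,z_n^T,u_1^{d_1},\dots,u_m^{d_m})$$
of the analytic local ring. It contains a power of the maximal ideal, so it defines an algebraic subscheme supported at $o$. It is a complete intersection, of multiplicity
$$e(\mathfrak a)=T^n\prod_i d_iw_i=T^nH^m .$$

Blow up this subscheme, and let $\mathcal E$ be the exceptional Cartier divisor. Let $\mathcal M$ denote the ample class $3L\Theta+H\mathsf h$ on $W$, and also its pull-back. We claim that
$$(\mathcal M-\theta_0\mathcal E)\cdot C\ge0 \tag{7}$$
for every irreducible curve $C$ on the blow-up.

For curves in $\mathcal E$, this holds because $-\mathcal E$ is relatively ample. For curves disjoint from $\mathcal E$, it is clear. Any other $C$ is the strict transform of a curve through $o$. Let $\widetilde C$ be its normalization. Then
$$\mathcal E\cdot C=\sum_{x\in\widetilde C,\ x\mapsto o}m_x,\qquad m_x=\min_{l,i}\{T\operatorname{ord}_xz_l,\ d_i\operatorname{ord}_xu_i\}.$$

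Suppose first that $C$ lies over $0\in A$. Some $Y_i$ is not identically zero on $C$, and $u_i=Y_i^{w_i}$ there. So $m_x\le H\operatorname{ord}_xY_i$. Summing gives $\mathcal E\cdot C\le H\,\mathsf h\cdot C$, and (7) follows.

Suppose now that $C$ has nonconstant projection to $A$. Choose $\alpha$ of least weight such that $Q=(\partial^\alpha P)|_{\widetilde C}$ is a nonzero rational function. By Lemma 7 this weight is at most $\theta-\theta_0$, so $\partial^\alpha\Phi$ has index at least $\theta_0$. At a point $x$ over $o$, a monomial of weight $\rho$ has order at least $\rho m_x$. Hence $Q$ has at least $\theta_0\,\mathcal E\cdot C$ zeros, counted with multiplicity.

To count its poles, put $\Psi=\vartheta^{2L}\Phi$. This is a polynomial in $u$ with entire coefficients, involving only monomials $u^b$ with $w\cdot b\le H$. The same is true of $\partial^\alpha\Psi$. Near any $x\in\widetilde C$, lift the map to $A$ to a holomorphic map $z$ into $\mathbb C^n$, and put $u_i=Y_i^{w_i}-f_i(z)$. By Leibniz's rule and the minimality of $\alpha$,
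$$Q=\vartheta(z)^{-2L}\,(\partial^\alpha\Psi)(z,u)\quad\text{near }x .$$

Put $a_x=\operatorname{ord}_x\vartheta(z)$ and $b_x=\max_i\{0,-\operatorname{ord}_xY_i\}$. The pole order of $u_i$ at $x$ is at most $a_x+w_ib_x$. So the pole order of $Q$ is at most $3La_x+Hb_x$. The sum of these bounds over $x$ is $\mathcal M\cdot C$. Since $Q$ has as many zeros as poles, (7) follows.

By Kleiman's theorem [L, Theorem 1.4.9], a $\mathbb Q$-Cartier divisor on a projective variety with nonnegative degree on all curves has nonnegative top self-intersection. Also $((-\mathcal E)^N)=-e(\mathfrak a)$ by [Fu, §4.3]. The mixed products of $\mathcal M$ and $\mathcal E$ vanish, because $\mathcal E$ lies over a point. Therefore
$$0\le\big((\mathcal M-\theta_0\mathcal E)^N\big)=\binom Nn(\Theta^n)(3L)^nH^m-\theta_0^NT^nH^m .$$
This is (4). ∎

## 5. Proof of Theorem 3

### 5.1. Fixed data

Choose local parameters $t_1,\dots,t_n\in F(A)$ at $0$. Represent $\lambda$ and $\lambda'$ by closed rational 1-forms of the second kind, defined over $F$ and regular at $0$. For this, take the component of a Čech–de Rham cocycle on an affine open set containing $0$. Choose an effective very ample divisor $\Theta$ over $F$ that avoids $0$ and dominates the polar divisors of these two forms and of the $t_l$.

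For each embedding $\sigma$ of $F$, write $A^\sigma(\mathbb C)=\mathbb C^n/\Lambda_\sigma$. The two conjugate forms have meromorphic primitives $f^\sigma,g^\sigma$ on $\mathbb C^n$ that vanish at $0$. The functions $f^\sigma,g^\sigma,t_l^\sigma$ lie in $\mathcal Q(\Theta^\sigma)$, and
$$f^\sigma[\gamma]=\int_\gamma\lambda^\sigma,\qquad g^\sigma[\gamma]=\int_\gamma\lambda'^\sigma .$$
Their Taylor series in $t^\sigma$ are the images under $\sigma$ of two series $f,g\in F[[t]]$.

There is a positive integer $c_0$ such that, for every $s\in\mathbb N^n$,
$$|s|\,c_0^{|s|}\,[t^s]f\in\mathcal O_F,\qquad |s|\,c_0^{|s|}\,[t^s]g\in\mathcal O_F. \tag{8}$$
This is Eisenstein's argument. The series $\sum t_l\,\partial f/\partial t_l$ and $\sum t_l\,\partial g/\partial t_l$ are rational functions on $A$, regular and vanishing at $0$. Include them among functions $y$ such that $(t,y)$ embeds an affine neighbourhood of $0$ and sends $0$ to the origin. The Jacobian criterion gives equations $y=G(t,y)$, where the components of $G$ lie in the ideal $(t)+(y)^2$ of $F[t,y]$. Let $d$ be a common denominator of their coefficients. The substitution $t=d^2t'$, $y=dy'$ gives equations of the same shape over $\mathcal O_F$. Iteration shows that $y'$ has coefficients in $\mathcal O_F$, so $c_0=d^2$ works.

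Let $\Sigma$ be the set of embeddings of $F$ that are the identity on $k$. For $\sigma\in\Sigma$ put
$$\phi_\sigma=f^\sigma-\xi g^\sigma .$$
This function is periodic under $\Lambda^0_\sigma$. Fix a constant $c$ for which Lemma 5 holds for each of the tuples $(t_1^\sigma,\dots,t_n^\sigma,\phi_\sigma)$, $\sigma\in\Sigma$.

Finally, fix a closed polydisc $\mathbb D$ about $0$ in $t$-space. Take it so small that it corresponds to subsets of the neighbourhoods in Lemma 5, and that all the $t_l,f^\sigma,g^\sigma,\phi_\sigma$ are holomorphic and bounded by $1$ on it.

### 5.2. Parameters

Suppose that $\mu_k(\xi)>\kappa>2n/r$. Then $\kappa>1$, because $r\le 2n$. Put $\nu=\kappa/\tau$.

Every $\beta\in k$ can be written as $p/q$ with $p,q\in\mathcal O_k$ having all conjugates at most $c_ke^{h(\beta)}$ in modulus, where $c_k$ depends only on $k$. To see this, apply Minkowski's theorem to the denominator ideal of $\beta$ and the region $|\sigma q|\le c_ke^{h(\beta)}/\max(1,|\sigma\beta|)$.

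By Northcott's theorem, hypothesis (a), and the strict inequality $\mu_k(\xi)>\kappa$, there are therefore triples $(p,q,w)$, with $p,q\in\mathcal O_k$ and $w$ an arbitrarily large integer, such that
$$|\sigma p|,|\sigma q|\le e^{w}\ \text{ for all }\sigma,\qquad |q\xi-p|\le e^{(1-\nu)w},\qquad qf^{\rm id}-pg^{\rm id}\text{ is nondegenerate}. \tag{9}$$

As $\theta\to1^-$, the quotient $(\theta^{1-r/(2n)}-\theta)/(1-\theta)$ tends to $r/(2n)>1/\kappa$. So we can fix $\theta$ and $\theta_1$ with $0<\theta<\theta_1<\theta^{1-r/(2n)}\le1$ and
$$2\varepsilon:=\kappa(\theta_1-\theta)-(1-\theta)>0. \tag{10}$$
Next fix positive rationals $\varrho,\theta_0$ with
$$\varrho^n<\theta_0<\theta,\qquad \theta_1<\varrho^{\,n-r/2}. \tag{11}$$

From now on, implied constants depend only on the data fixed so far. We make three further choices, in this order:

1. a large integer $m$;
2. triples $(p_i,q_i,w_i)$, $1\le i\le m$, satisfying (9), with $w_1\ge\varrho^{-m}$, $w_1>m^2\Delta$ and $w_{i+1}>\Delta w_i$, where $\Delta$ is as in §4;
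3. a large integer $H$ for which $T=H/m^2$, $L=\varrho^mH$ and all $d_i=H/w_i$ are integers.

None of the lower bounds required of $m$ will depend on the triples or on $H$. Put $R=(\nu\varrho^{-m})^{1/2}$, so that $LR^2=\nu H$.

Condition (3) holds by construction. For large $m$, condition (2) holds and $R\ge c$. Inequality (4) would read
$$\theta_0^{\,n+m}\,m^{-2n}\le\binom{n+m}n3^n(\Theta^n)\varrho^{nm}.$$
Since $\varrho^n<\theta_0$, we may take $m$ so large that (4) is false.

### 5.3. The auxiliary polynomial

Let $\mathcal V\subset\mathbb C[t,X]$ be spanned by the monomials $t^sX^a$ with $|s|\le L$ and $w\cdot a\le H$. As $H\to\infty$,
$$\mathcal N(y):=\#\{a\in\mathbb N^m:w\cdot a\le yH\}\sim\frac{(yH)^m}{m!\,w_1\cdots w_m}\qquad(y>0).$$
The dimension $v$ of $\mathcal V$ is at least $L^n\mathcal N(1)/n!$, and it grows polynomially in $H$.

For $Q\in\mathcal V$ and $w\cdot a\le H$, define a polynomial in $t$ and one further variable $Y$ by
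$$Q^{[a]}(t,Y)=\frac1{a!}(\partial_X^aQ)(t,q_1Y,\dots,q_mY).$$
It has total degree at most $2L$, and by (9),
$$\|Q^{[a]}\|\le2^Le^{H-w\cdot a}\|Q\|. \tag{12}$$

Let $\mathcal V_0\subset\mathcal V$ be the subspace defined by the following conditions: for every $\sigma\in\Sigma$ and every $a$ with $w\cdot a\le\theta_1H$, the function $Q^{[a]}(t^\sigma,\phi_\sigma)$ vanishes to order at least $cL$ at all $\gamma\in\Lambda_\sigma$ with $|\gamma|\le R$.

This function is $\Lambda_\sigma^0$-periodic. By (b), the points $\gamma$ in question fall into $O(R^{2n-r})$ classes modulo $\Lambda^0_\sigma$. Each class imposes $O(L^n)$ linear conditions. So for large $H$, the codimension $v_0$ of $\mathcal V_0$ satisfies
$$\frac{v_0}v=O\Big(\frac{\mathcal N(\theta_1)}{\mathcal N(1)}R^{2n-r}\Big)=O\Big(\big(\theta_1\varrho^{-(n-r/2)}\big)^m\Big).$$
By (11), for large $m$ we have
$$2v_0(\nu+\varepsilon+1)<\varepsilon v. \tag{13}$$

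Declare the monomials orthonormal. At least $e^{\varepsilon Hv}$ elements of $\mathcal V$ have integer coefficients in $[0,e^{\varepsilon H}]$. Their orthogonal projections to $\mathcal V_0^\perp$ lie in a ball of radius $ve^{\varepsilon H}$ and real dimension $2v_0$. For large $H$, this ball can be covered by at most $e^{2v_0(\nu+\varepsilon+1)H}$ sets of diameter at most $e^{-\nu H}/v$.

By (13), two of these polynomials project into the same set. Their difference is a nonzero polynomial $P\in\mathcal V\cap\mathbb Z[t,X]$ whose orthogonal decomposition satisfies
$$P=P'+P'',\qquad P'\in\mathcal V_0,\qquad \|P\|,\|P'\|\le ve^{\varepsilon H},\qquad \|P''\|\le e^{-\nu H}.$$

Let $\sigma\in\Sigma$. If $w\cdot a\le\theta_1H$, apply Lemma 5 to $P'^{[a]}$ and the trivial bound to $P''^{[a]}$. With (12) and $LR^2=\nu H$, this gives
$$|P^{[a]}(t,\phi_\sigma)|\le2^{L+1}v\,e^{(1+\varepsilon)H-w\cdot a}\,e^{-\nu H}\quad\text{on }\mathbb D .$$
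If $w\cdot a>\theta_1H$, then (12) gives the same bound with the last factor replaced by $1$. In both cases that factor is at most $e^{-\nu(\theta_1H-w\cdot a)}$. Hence, for all $a$,
$$|P^{[a]}(t,\phi_\sigma)|\le2^{L+1}v\,\exp\big((1+\varepsilon-\nu\theta_1)H+(\nu-1)\,w\cdot a\big)\quad\text{on }\mathbb D. \tag{14}$$

### 5.4. A nonzero algebraic number

Put $f_i=q_if-p_ig$ and
$$\Phi(t,u)=P\big(t,f_1(t)+u_1,\dots,f_m(t)+u_m\big)\in F[[t]][u].$$
This series is nonzero, since $P\ne0$.

We apply Proposition 6 at the given embedding $F\subset\mathbb C$. The $t_l$ are algebraically independent, so $P(t(z),X)$ is nonzero. Its coefficients lie in $H^0(A,L\Theta)$, and the $f_i$ are nondegenerate by (9). The change of coordinates from $z$ to $t$ preserves the order at $0$ of the coefficient of each $u^b$, so it preserves the index. Since (4) is false, $\Phi$ has index less than $\theta$.

Let $\zeta\,t^su^b$, with $\zeta\in F^\times$, be a term of $\Phi$ of least weight. Then
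$$|s|<T,\qquad x:=\frac{w\cdot b}H<\theta .$$

**The denominator of $\zeta$.** Let $\tilde f_i$ be the sum of the terms of $f_i$ of degree at most $T/d_i$. Every monomial of $f_i-\tilde f_i$ has weight greater than $1/d_i$, which is the weight of $u_i$. So the substitution $u_i\mapsto u_i-(f_i-\tilde f_i)$ does not change the terms of least weight in $\Phi$. Thus $\zeta$ is also the coefficient of $t^su^b$ in
$$P(t,\tilde f_1+u_1,\dots,\tilde f_m+u_m).$$

Put $\ell_i=\operatorname{lcm}(1,\dots,\lfloor T/d_i\rfloor)$. Chebyshev's estimate gives $\log\ell_i=O(T/d_i)$. By (8), $\ell_i\tilde f_i(c_0t)\in\mathcal O_F[t]$. Since $\deg_{X_i}P\le d_i$, the integer $\mathsf d=c_0^{T}\prod_i\ell_i^{d_i}$ satisfies
$$\mathsf d\,\zeta\in\mathcal O_F,\qquad \log\mathsf d=O(mT)=O(H/m). \tag{15}$$

**A bound at every embedding.** Let $\sigma$ be any embedding of $F$. On $\mathbb D$ we have $|\sigma f_i|\le2e^{w_i}$. So the coefficient of $u^b$ in $\sigma\Phi$ is at most $4^Lv\,e^{(1+\varepsilon-x)H}$ in modulus on $\mathbb D$. Extracting the coefficient of $t^s$ by Cauchy's inequality costs a factor $e^{O(T)}$. Since $L\le T=H/m^2$ and $\log v=o(H)$, for large $H$ we get
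$$\frac{\log|\sigma\zeta|}H\le1-x+\varepsilon+O(1/m). \tag{16}$$

**A better bound for $\sigma\in\Sigma$.** Here $\sigma f_i=q_i\phi_\sigma+(q_i\xi-p_i)g^\sigma$. By Taylor's formula, the coefficient of $u^b$ in $\sigma\Phi$ is
$$\sum_{a\ge b}\binom ab\,P^{[a]}(t,\phi_\sigma)\prod_i\big((q_i\xi-p_i)g^\sigma\big)^{a_i-b_i}.$$
The sum has at most $v$ nonzero terms, and $\binom ab\le2^L$ in each of them. By (9), the product is at most $e^{(1-\nu)w\cdot(a-b)}$ in modulus on $\mathbb D$. By (14), the sum is therefore bounded on $\mathbb D$ by
$$2^{2L+1}v^2\exp\big((1+\varepsilon-\nu\theta_1+(\nu-1)x)H\big).$$
Cauchy's inequality now gives
$$\frac{\log|\sigma\zeta|}H\le1-x-\nu(\theta_1-x)+\varepsilon+O(1/m). \tag{17}$$

The same bound holds at the complex conjugate of $\sigma$. The embeddings in $\Sigma$ and their complex conjugates make up exactly the proportion $\tau$ of all embeddings of $F$.

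### 5.5. The contradiction

The nonzero algebraic integer $\mathsf d\,\zeta$ has norm at least $1$ in absolute value. Average (16) and (17) over the embeddings of $F$, and use (15) and $\tau\nu=\kappa$. This gives
$$0\le1-x-\kappa(\theta_1-x)+\varepsilon+O(1/m).$$
The expression $1-x-\kappa(\theta_1-x)$ increases with $x$, because $\kappa>1$. Since $x<\theta$, it is at most $-2\varepsilon$ by (10). Therefore
$$0\le-\varepsilon+O(1/m).$$
The implied constant does not depend on $m$, on the triples, or on $H$, so this is false for large $m$. Hence $\mu_k(\xi)\le2n/r$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
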